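\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{qn}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\df}{\operatorname{def}}
\title{Hamilton cycles in vertex transitive digraphs:\\ a converse to Rankin's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In the oldest paper on Hamilton cycles in Cayley digraphs, Rankin found a parity obstruction to their existence. We prove that in the absence of short relations it is the only obstruction. Suppose that $a,b$ generate a group of order $n$, that $ab^{-1}$ has order $k$, and that there is no other relation of length less than $C\log(k\log n)$, with powers of $ab^{-1}$ counted as having length zero. Then the Cayley digraph is Hamiltonian if and only if $k$ is even or $\langle a\rangle$ has odd index.

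We prove the corresponding statement for connected vertex transitive digraphs of every degree. Under its hypothesis there is always a directed Hamilton path and the perimeter gap is $o(n)$, and from out-degree four onwards there is always a directed Hamilton cycle. Nothing is assumed about expansion, diameter or the structure of the group.
\end{abstract}

\section{Introduction}

Which connected vertex transitive digraphs have a directed Hamilton cycle? The question goes back to Rankin's work on change ringing \cite{rankin}, some twenty years before Lov\'asz posed its undirected version. Rankin showed that if $ab^{-1}$ has odd order and the Cayley digraph $\mathrm{Cay}(G,\{a,b\})$ is Hamiltonian, then $\langle a\rangle$ has odd index in $G$. The reason is that all cycle factors of such a digraph are permutations of the same sign, so their numbers of cycles have the same parity.

Other obstructions exist. Trotter and Erd\H{o}s \cite{TE} found arithmetic ones when $a$ and $b$ commute. Milnor observed that if $a^2=b^3=1$ and $|G|>9|ab^2|$, then there is not even a Hamilton path (see \cite{morris}). Buci\'c, Hendrey, Mohar, Steiner and Yepremyan \cite{BHMSY} answered a question of Alspach by showing that the \emph{perimeter gap}, the number of vertices missed by a longest directed cycle, is unbounded. They also found a cycle of length $\Omega(n^{1/3})$ in every connected vertex transitive digraph on $n$ vertices. Li and Methuku \cite{LM} improved these results to a gap of $n/12$ and a cycle of length $\Omega(\sqrt n)$. For undirected graphs, Ma and Zhao \cite{MZ} recently obtained a cycle of linear length.

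The known ways to reach a Hamilton cycle need much more. They use special algebraic structure, as in Witte's theorem on $p$-groups \cite{witte}, or, for undirected graphs, large degree \cite{BDMP} or expansion \cite{BJ,DMMPS,muyesser}. We give a criterion of a different kind, which applies already in out-degree two. The non-Hamiltonian examples above all have short relations, and we show that without short relations only Rankin's obstruction remains.

Let $D$ be a connected vertex transitive digraph of out-degree $d\ge2$. Consider the equivalence relation on arcs generated by having a common tail or a common head. Its classes are called \emph{alternets}. Each is a connected $d$-regular bipartite graph with $m$ tails and $m$ heads, for some $m\ge d$, and a cycle factor of $D$ is a choice of a perfect matching in each alternet. For $d=2$ the alternets are Rankin's alternating cycles. The arcs entering a vertex $v$ lie in one alternet $\inn(v)$, and those leaving it lie in one alternet $\out(v)$. The \emph{alternet graph} $Q(D)$ has the alternets as its vertices, with one edge directed from $\inn(v)$ to $\out(v)$ for each vertex $v$ of $D$. By its girth we mean that of the underlying undirected multigraph.

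\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $D$ be a connected vertex transitive digraph on $n$ vertices, of out-degree $d\ge2$, whose alternets have $m$ tails. Suppose that $Q(D)$ has girth $g\ge C\log_d(m\log n)$.
\begin{enumerate}[label=(\roman*)]
\item If some cycle factor of $D$ has an odd number of cycles, then $D$ is Hamiltonian.
\item Otherwise, $D$ has a cycle factor with exactly two cycles, one of which has length at most $n/\log^{30}n$.
\end{enumerate}
In particular, $D$ has a directed Hamilton path.
\end{theorem}

The condition in (i) is clearly necessary, so the theorem decides Hamiltonicity for all these digraphs. In Rankin's setting it reads as follows.

\begin{cor}\label{cor:rankin}
Let $a,b$ generate a group $G$ of order $n$, and let $c=ab^{-1}$ have order $k\ge2$. Suppose that no word $c^{i_0}a^{\pm1}c^{i_1}\cdots a^{\pm1}c^{i_t}$ with $t<C\log(k\log n)$ that is non-trivial in the free product $\mathbb Z_k*\mathbb Z$ equals $1$ in $G$. Then $\mathrm{Cay}(G,\{a,b\})$ is Hamiltonian if and only if $k$ is even or $\langle a\rangle$ has odd index in $G$.
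\end{cor}

\begin{cor}\label{cor:four}
If $D$ satisfies the hypothesis of Theorem~\ref{thm:main} and $d\ge4$, then $D$ is Hamiltonian.
\end{cor}

For fixed $m$ the required girth is only of order $\log\log n$. For instance, let $H$ be any finite group, embed $H*\mathbb Z$ in a general linear group over the integers, and reduce modulo a large integer. By the argument of Margulis \cite{margulis}, the resulting Cayley digraphs with alternets modelled on $H$ have $g=\Omega(\log n)$. One can then adjoin a cyclic factor of order doubly exponential in $g$ without losing the hypothesis. So the theorem also covers digraphs of diameter $n^{1-o(1)}$, which are very poor expanders.

\medskip
\textbf{Notation.} Digraphs are finite and logarithms without a subscript are to base two. Walks, paths and cycles in $D$ are directed. A walk \emph{uses} an alternet if one of its arcs lies in it. A vertex $v$ is \emph{incident} with the alternets $\inn(v)$ and $\out(v)$. For a matrix $P$ and a set $X$ we write $P(u,X)=\sum_{x\in X}P(u,x)$.

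\section{Cycle factors with many switches}

We begin with an outline. In Section~\ref{s:hub} we construct a \emph{hub}, a small bundle of parallel paths whose ends can be permuted without changing the vertices it covers. Such permutation networks are familiar from work on expanders \cite{DMMPS,muyesser}. We have no expansion with which to build one. Instead we use a time at which a random walk spreads slowly, so that its distribution hardly depends on the starting point. This is an $\ell^2$ relative of the entropy argument in \cite{BDKY}.

In Section~\ref{s:factor} we scatter copies of the hub and choose the other matchings at random. The local lemma gives a cycle factor consisting of short paths between hubs. In Section~\ref{s:connect} we use a theorem of Aharoni and Berger to make these paths connect the hubs robustly. It then remains to find an Euler tour with prescribed parities, which we do in Section~\ref{s:parity}.

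Throughout, $D$ is as in Theorem~\ref{thm:main}, $Q=Q(D)$, $\Gamma=\mathrm{Aut}(D)$, and
\[
N=m\log n,\qquad h=\lfloor g/10\rfloor,\qquad r=\lfloor g/100\rfloor .
\]
The graph $Q$ is connected and $2m$-regular, and $\Gamma$ is transitive on its vertices. Counting the vertices of a ball gives $g\le2\log n\le N$ and $n\ge d^h$. Also $g\ge C$, so $N$ is large. We call a quantity \emph{polynomial} if it is at most $N^{O(1)}$ and \emph{negligible} if it is at most $N^{O(1)}d^{-\Omega(g)}$. All implied constants are absolute and independent of $C$. As $d^g\ge N^C$, a negligible quantity is as small as we need once $C$ is large.

Balls of radius $4h$ in $Q$ are trees, and a walk in $D$ gives a directed, hence non-backtracking, walk in $Q$. It follows that
\begin{equation}\label{eq:tree}
\text{different walks of length at most $h$ from a vertex of $D$ end at different vertices.}
\end{equation}

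\subsection{Hubs}\label{s:hub}

Choose two perfect matchings of an alternet whose symmetric difference is a single cycle, say of length $2k$, with $k$ even if possible. If this is impossible, then any two perfect matchings of an alternet differ by an even permutation. Put $p=mN^{30}$. Call a permutation of $p$ points \emph{admissible} if it is even or if $k$ is even.

A \emph{station} is a set of $N^{30}$ alternets, so it has $p$ tails and $p$ heads. We consider a sequence of stations $S_0,\dots,S_J$ with $J$ odd. For each $j\ge1$ we have $p$ paths, called \emph{bridges}, joining the heads of $S_{j-1}$ bijectively to the tails of $S_j$. We require that the alternets of the stations and the alternets containing the individual arcs of the bridges are all distinct. These alternets form the \emph{body}. The vertices of the bridges, including their ends, are \emph{inner}. The tails of $S_0$ are the \emph{in-ports} and the heads of $S_J$ are the \emph{out-ports}.

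Each alternet of the body is given a \emph{default} perfect matching, containing its bridge arc if it has one. The default arcs form $p$ disjoint paths from the in-ports to the out-ports, the \emph{wires}. The heads of $S_{(J-1)/2}$ are the \emph{middle vertices}. They cut the wires, and the body, into two \emph{halves}.

\begin{definition}
Such a structure is a \emph{hub} if the following hold.
\begin{enumerate}[label=(H\arabic*)]
\item By changing matchings only in the stations of one half, whichever we choose, the ends of the wires of that half can be permuted by any admissible permutation.
\item If $\inn(w)$ is in the body and $w$ is not inner, then no walk of length at most $r$ from $w$ uses the body.
\item Walks of length at most $r$ from different out-ports use no common alternet.
\end{enumerate}
\end{definition}

To find the bridges we use the lazy walk with matrix $\tilde P=(I+A)/(d+1)$, where $A$ is the adjacency matrix. A \emph{lazy walk} $\omega=(\omega_0,\dots,\omega_t)$ stays put or follows an arc at each step, and has weight $w(\omega)=(d+1)^{-t}$. Put $\eps=d^{-h/2}$. By \eqref{eq:tree}, the entries of $\tilde P^h$ are at most $(2/(d+1))^h\le\eps$. Since $\tilde P$ is doubly stochastic, the same holds for $\tilde P^t$ with $t\ge h$.

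Call two vertices \emph{close} if some walk of length at most $r+1$ has its first arc in an alternet incident with one of them and its last arc in an alternet incident with the other. Each vertex is close to at most $K=N^{O(1)}d^r$ vertices, and $K\sqrt\eps$ is negligible. A lazy walk is \emph{clean} if $\omega_i$ and $\omega_j$ are not close whenever $j-i\ge h$. Let $W_t(u,v)$ be the total weight of the clean lazy walks of length $t$ from $u$ to $v$, and put
\[
a_t=\sum_vW_t(u,v)^2=\sum_uW_t(u,v)^2 .
\]
By transitivity these sums are equal and do not depend on the remaining vertex. We have $W_1=\tilde P$ and $W_{s+t}\le W_sW_t$ entrywise. Also $a_t\le1$, with $a_t\le\eps$ for $t\ge h$. A random lazy walk of length $t\le N^{100}$ is clean with probability at least $1-t^2K\eps\ge1/2$, so $a_t\ge1/(4n)$ for these $t$.

\begin{lemma}\label{lem:scale}
Let $\gamma=N^{-80}$. There is an integer $T$ with $5h\le T\le N^{82}$ such that:
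\begin{enumerate}[label=(\alph*)]
\item $a_sa_{T-s}\le4\eps a_T$ for $h\le s\le T-h$, and $a_{T-s}\le4a_T$ and $a_s\le 1$ for $s<h$;
\item $W_s(u,v)^2a_{T-s}\le8\eps a_T$ for $h\le s\le T$ and all $u,v$;
\item every row or column $f$ of $W_T$ satisfies $\sum_{uv\in A(D)}(f(u)-f(v))^2\le(d+1)^2\gamma a_T$.
\end{enumerate}
In particular, $a_sa_{T-s}\le4a_T$ for all $0\le s\le T$.
\end{lemma}

\begin{proof}
Put $b_t=e^{\gamma t}a_t$. Let $T+1$ be the least $t\ge6h$ such that $b_t\ge b_s$ for all $s\in[t/3,t]$. We have $b_t\le2\eps$ for $h\le t<6h$, and by induction the same holds for $h\le t\le T$. Since $a_t\ge1/(4n)$ for $t\le N^{100}$, it follows that $T$ exists and $T\le N^{82}$. We have obtained
\[
a_s\le2e^{-\gamma s}\ \ (s\le T),\qquad a_s\le2\eps e^{-\gamma s}\ \ (h\le s\le T),\qquad a_s\le2e^{\gamma(T-s)}a_T\ \ (T/2\le s\le T).
\]
These give (a), and also (b) for $s\le T/2$, as $W_s(u,v)^2\le a_s$. For $s>T/2$ put $j=\lceil T/2\rceil$. By Cauchy--Schwarz, $W_s(u,v)^2\le a_ja_{s-j}$. The numbers $s-j$ and $T-s$ sum to $T-j\ge2h$, so one of them is at least $h$. Hence $a_{s-j}a_{T-s}\le4\eps e^{-\gamma(T-j)}$, and (b) follows.

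For a row $f$ we have $\|f\tilde P\|^2\ge a_{T+1}\ge(1-\gamma)\|f\|^2$. The difference $\|f\|^2-\|f\tilde P\|^2$ is the sum over $v$ of the variance of $f$ on $v$ and its in-neighbours. This is at least $(d+1)^{-2}\sum_{uv\in A(D)}(f(u)-f(v))^2$. Columns are treated symmetrically.
\end{proof}

\begin{lemma}\label{lem:hub}
$D$ contains a hub whose body is incident with a polynomial number of vertices.
\end{lemma}

\begin{proof}
\emph{The stations.} Fix a vertex $o$. In $Q$, take $N^{30}$ directed paths of length $\lceil30\log_mN\rceil\le h-4$ from $\out(o)$. Extend each, without backtracking, by four edges of alternating directions, and let $S$ be the set of their ends. In the tree around $\out(o)$, the path between two members of $S$ changes direction at least three times. So within this tree they are not joined by a walk made of three directed pieces. All our stations will be images $\varphi_jS$ with $\varphi_j\in\Gamma$, and (H3) follows.

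Fix default matchings in $S$, one of which is among the two matchings chosen above. Replacing it by the other applies a $k$-cycle to the wires. The bridges into $\varphi_jS$ will follow a bijection $\pi_j$ from the heads of $S$ to its tails which we are free to prescribe. We can therefore prescribe the $k$-cycle available at each station. Every even permutation is a product of at most $p$ cycles of length three, and each of these is a product of two $k$-cycles. So there is a list of at most $2p^4+1$ cycles of length $k$ such that every admissible permutation is the product of a sublist. Using this list in each half gives (H1), with $J$ polynomial.

\emph{One step.} Choose $(\varphi,\psi)\in\Gamma^2$ with probability $nW_T(\varphi o,\psi o)^2/(a_T|\Gamma|^2)$. Call the pair \emph{good} if $W_T(\varphi y,\psi x)\ge\frac12W_T(\varphi o,\psi o)$ for every head $y$ and tail $x$ of $S$. Every orbit of arcs has at least $n$ elements, and $x,y$ are within distance $3N^2$ of $o$ in the underlying graph of $D$. So for \emph{uniform} $\varphi,\psi$, Lemma~\ref{lem:scale}(c) and the triangle inequality in $L^2$ give
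\[
\mathbb E\big(W_T(\varphi y,\psi x)-W_T(\varphi o,\psi o)\big)^2=O(N^6\gamma a_T/n).
\]
Thus our pair fails to be good with probability $O(p^2N^6\gamma)\le1/2$. Condition on its being good. Then, independently for each head $y$, choose a clean lazy walk of length $T$ from $\varphi y$ to $\psi\pi_j(y)$, with probability proportional to its weight. This distribution is $\Gamma$-invariant, so each of $\varphi$ and $\psi$ is uniform.

Let $\omega,\omega'$ be the walks chosen for heads $y,y'$, where $\omega'$ is an independent second sample if $y=y'$. By goodness, each outcome $(\varphi,\psi,\omega,\omega')$ has probability at most $8n\,w(\omega)w(\omega')/(a_T|\Gamma|^2)$. Summing over $\psi$ by Cauchy--Schwarz,
\begin{equation}\label{eq:pair}
\Pr(\omega_s=z,\ \omega'_{s'}=z'\mid\varphi)\le\frac8{a_T}W_s(\varphi y,z)W_{s'}(\varphi y',z')\sqrt{a_{T-s}a_{T-s'}} .
\end{equation}
Taking $s'=0$ and using Lemma~\ref{lem:scale}(b), and then arguing symmetrically from the other end, we get
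\begin{equation}\label{eq:one}
\Pr(\omega_s=z\mid\varphi)=O(\sqrt\eps)\ \ (s\ge h),\qquad \Pr(\omega_s=z\mid\psi)=O(\sqrt\eps)\ \ (s\le T-h).
\end{equation}
Part (b) with $s=T$ also shows that, given $\varphi$, each value of $\psi$ has probability at most $16\eps n/|\Gamma|$.

\emph{The chain.} Glue $J$ such steps into a Markov chain, with step $j$ leading from $\varphi_{j-1}$ to $\varphi_j$. A \emph{position} is a term of one of the chosen lazy walks. We claim that with positive probability
\begin{itemize}
\item[$(*)$] any two close positions are less than $h$ steps apart on the same walk, or are both less than $h$ steps from the same station.
\end{itemize}
There are polynomially many pairs, so it suffices to show that any other pair is close with negligible probability. On a single walk this is ensured by cleanliness. Take positions at times $s,s'$ on different walks of one step, and sum \eqref{eq:pair} over close pairs $z,z'$.
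\begin{itemize}
\item Suppose that $s$ or $s'$ lies in $[h,T-h]$. The sum of $W_s(\varphi y,z)W_{s'}(\varphi y',z')$ over close pairs is at most $K\sqrt{a_sa_{s'}}$, so Lemma~\ref{lem:scale}(a) gives the bound $O(K\sqrt\eps)$.
\item Otherwise we may assume $s<h$ and $s'>T-h$. We get the same bound from $\sum_zW_s(\varphi y,z)\le1$, from $a_{T-s}\le4a_T$, and from Lemma~\ref{lem:scale}(b) for $s'$.
\end{itemize}
Now take time $s$ in step $i$ and time $s'$ in step $j>i$. If $s'\ge h$, condition on the steps before $j$ and use \eqref{eq:one}. If $s\le T-h$, condition on the steps after $i$ and use \eqref{eq:one}. In the remaining case $j\ge i+2$, and we condition on the first $j-2$ steps. The law of $\varphi_{j-1}$ is then at most $16\eps n$ times the uniform law, under which the later position would be a uniform vertex. So this position takes each value with probability at most $16\eps$. The claim follows.

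Fix an outcome satisfying $(*)$, and delete the stationary steps to obtain the bridges. It remains to check distinctness of the alternets and (H2). A violation gives two occurrences of alternets in the body joined by a directed walk $\mathcal W$ in $Q$ of length at most $r$. Either the occurrences are different and $\mathcal W$ is trivial, or $\mathcal W$ starts with an edge which is not an inner vertex. The corresponding positions are close, so by $(*)$ everything below takes place in a ball of $Q$ which is a tree.

If the two occurrences are attached along their bridges to different alternets of one station, then these alternets are joined by three directed pieces, which is impossible. Otherwise the occurrences are joined by a non-backtracking walk whose edges are inner vertices, and which is trivial only if they coincide. In a tree this walk must equal $\mathcal W$, a contradiction.
\end{proof}

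\subsection{A random cycle factor}\label{s:factor}

Let $\kappa\ge p$ be the number of vertices incident with the body of our hub. Every wire has length at most $\kappa$. Choose $r_0$ so that $\lambda=d^{r_0}$ satisfies $\kappa N^{40}\le\lambda<\kappa N^{41}$, and put
\[
\rho=\lambda^{-4},\qquad \tau=16r_0,\qquad L=\Big\lceil\frac{N^3}{\rho p}\Big\rceil,\qquad \ell=\Big\lfloor\frac{N^{-18}}{\rho p}\Big\rfloor .
\]
Then $L$ is polynomial, $4\kappa\le L\le2N^{21}\ell$, and $17r_0\le r$ for large $C$. Let $P=A/d$. By \eqref{eq:tree} the entries of $P^t$ are at most $d^{-t}$ for $t\le h$.

\begin{lemma}\label{lem:place}
There is a family of copies of the hub with disjoint bodies and the following properties. Here $X$ is the set of their in-ports and $U$ is the set of vertices incident with their bodies.
\begin{enumerate}[label=(P\arabic*)]
\item If $\inn(w)$ is in a body and $w$ is not inner, then no walk of length at most $r_0$ from $w$ uses any body.
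\item $P^t(u,X)=O(p(\rho+d^{-t}\log n))$ and $P^t(u,U)=O(\kappa(\rho+d^{-t}\log n))$ for all $u$ and $t\le h$.
\item $P^\tau(u,X)\ge\rho p/2$ for all $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each vertex $v$, take the image of the hub under an independent uniform automorphism sending $o$ to $v$. By Chernoff's inequality we may fix these $n$ copies so that each vertex is an in-port of between $3p/4$ and $2p$ of them, and is incident with at most $2\kappa$ of their bodies. Two copies \emph{clash} if some walk of length at most $r_0+1$ has its first arc in one body and its last arc in the other. Each copy clashes with $O(\kappa^2\lambda)\le\lambda^3$ others.

Select each copy independently with probability $\rho$, and keep the selected copies that clash with no other selected copy. Together with (H2), this gives (P1). Each selected copy contributes at most $pd^{-t}$ to $P^t(u,X)$ and at most $\kappa d^{-t}$ to $P^t(u,U)$. So Chernoff's inequality gives (P2) with high probability.

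The mean of $P^\tau(u,X)$ is at least $0.7\rho p$. Changing whether a copy $H$ is selected changes it by at most some $c_H$, where $c_H\le2\lambda^3pd^{-\tau}$ and $\sum_Hc_H\le4\lambda^3p$. Thus $\sum_Hc_H^2\le8p^2\lambda^{-10}$. By the bounded differences inequality, (P3) fails for a given $u$ with probability at most $e^{-\lambda^2/100}$.
\end{proof}

Fix such a family, and from now on let ``hub'' mean one of its members. An alternet outside the bodies is \emph{free}. A \emph{route} is a walk which uses only default arcs inside the bodies. Its \emph{weight} is $d^{-j}$, where $j$ is the number of its arcs in free alternets. The weights of routes of a given length form a doubly stochastic matrix. A route is \emph{outer} if none of its arcs is on a wire. By (P1), in an outer route any two arcs lying in bodies are separated by at least $r_0$ other arcs.

\begin{lemma}\label{lem:hit}
\begin{enumerate}[label=(\alph*)]
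\item The outer routes of length $\lfloor L/2\rfloor$ from any vertex have total weight at most $n^{-10}$.
\item The outer routes of length at most $\ell$ from any out-port to $X$ have total weight at most $1/100$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) An outer route can meet $X$ only at its end. As $\tau\le N$, it suffices to show that a random route from a vertex $y$, which is neither inner nor in $X$, reaches $X$ in fewer than $2\tau$ steps with probability at least $\rho p/10$. Let $\theta(y)$ be the probability that the $P$-walk from $y$ uses a body in its first $r_0$ steps.

Suppose that $\theta(y)\le1/2$. By (P3), with probability at least $\rho p/4$ the $P$-walk avoids the bodies for $r_0$ steps and is in $X$ at time $17r_0$. Suppose that such a walk uses a body, for the last time in step $t>r_0$. Then its $t$-th vertex is in $U$ and is not inner, so $t'=17r_0-t\ge r_0$ by (P1). One of $t,t'$ is at least $8r_0$. So by (P2) these walks have total probability at most
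\[
\sum_tP^t(y,U)\max_uP^{t'}(u,X)=O\Big(\tau\kappa p\cdot\rho\cdot\frac{\log n}\lambda\Big)\le\frac{\rho p}{20}.
\]
The remaining walks are routes, and they have total weight at least $\rho p/5$.

If $\theta(y)>1/2$, then with probability more than $1/2$ the random route uses a body in its first $r_0$ steps. On first doing so it has either reached $X$ or, by (P1), moves to a vertex $w$ with $\theta(w)=0$. Now apply the previous case.

(b) By (P1) such a route has length $t\ge r_0$, and any $\tau$ consecutive arcs of it include at most $16$ arcs in bodies. By (P2), the routes with $t\le\tau$ have total weight $O(\tau d^{16}p\log n/\lambda)$. For each $t>\tau$, the last $\tau$ steps show that the total weight is at most $d^{16}\max_uP^\tau(u,X)=O(N^{16}\rho p)$. Summing over $t\le\ell$ gives $O(N^{-2})$ in all.
\end{proof}

A \emph{strand} of a cycle factor is a segment leading from a middle vertex of a hub to the next middle vertex of a hub.

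\begin{lemma}\label{lem:factor}
There is a cycle factor $F$, using the default matchings in all bodies, such that:
\begin{enumerate}[label=(F\arabic*)]
\item every cycle of $F$ contains a middle vertex, and every strand has length at most $L$ and has at most one arc in each alternet;
\item the strands starting at any one hub have total length at least $p\ell/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose each free alternet into $d$ perfect matchings and choose one of them uniformly, independently for different alternets. In each configuration below we require that no free alternet is used twice. The probability that it appears in $F$ is then the product of the weights of its routes. We forbid:
\begin{enumerate}[label=(\Alph*)]
\item a route $v_0\dots v_t$ with $1\le t\le L$, with arcs in distinct alternets, with no middle vertex among $v_1,\dots,v_t$, and with $\out(v_t)=\out(v_0)$;
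\item a route $v_0\dots v_L$ with no middle vertex among $v_1,\dots,v_L$;
\item two outer routes of length at most $\ell$, from different out-ports of one hub, which end at tails of the same alternet;
\item $\lceil p/2\rceil$ outer routes of length at most $\ell$ from different out-ports of one hub to $X$.
\end{enumerate}
Avoiding (A) and (B) gives (F1). If half of the strands from a hub have length at most $\ell$, consider their outer parts. If these share no free alternet they form (D). Otherwise, truncating two of them at a first common free alternet gives (C). So avoiding all four types also gives (F2).

Each of these events depends on at most $pL$ choices. By the asymmetric local lemma, it suffices to show that the events depending on a given free alternet $Z$ have total probability at most $1/(4pL)$. We show that this total is negligible.

A route of type (B) is outer apart from at most $\kappa$ arcs at each end. By Lemma~\ref{lem:hit}(a), all events of type (B) together have probability at most $n^{-9}$. By Lemma~\ref{lem:hit}(b), all events of type (D) together have probability at most $n2^p100^{-p/2}$.

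Every configuration of type (A) or (C) contains an outer route of length $r$. For (C) this follows from (H3). For (A), we have $t\ge g$, so we may assume that the route has an arc on a wire. As it passes no middle vertex, its wire arcs form an initial segment, a final segment, or both. Hence $\out(v_0)=\out(v_t)$ lies in the body of a hub $H$. The route is not contained in a wire, by distinctness of the alternets of $H$ and by (H2). So it leaves the body of $H$ at a vertex which is not inner, and stays outer until it reaches a tail of that body again. By (H2) this takes at least $r$ steps.

An outer route of length $r'=\lfloor r/2\rfloor$ is determined by its ends, and has weight at most $d^{-\lfloor r'/2\rfloor}$. By double stochasticity, the routes of length at most $L$ with given ends that contain such a subroute have negligible total weight.

Now cut a configuration of type (A) or (C) at the tail of its arc in $Z$. We obtain two or three routes, arranged cyclically. Consecutive routes have ends which are equal, or are tails of one alternet, or are out-ports of one hub. So each of these ends determines the adjacent one up to $p$ choices. One of the routes contains an outer route of length $r'$. Starting from $Z$, choose the other routes one at a time, which gives a polynomial total weight. The last route then has polynomially many choices of ends and contributes a negligible factor.
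\end{proof}

\subsection{Connecting the hubs}\label{s:connect}

Suppose that every cycle of a cycle factor contains a middle vertex. Its \emph{hub digraph} has the hubs as vertices and the strands as arcs, so all in- and out-degrees equal $p$. The hub digraph of $F$ might be disconnected. We repair this using the following theorem.

\begin{theorem}[Aharoni and Berger \cite{AB}]\label{thm:AB}
Let $\mathcal M$ be a matroid on a finite set $E$, and let $\mathcal C$ be a graph on $E$ of maximum degree at most $\Delta$, where $\Delta\ge1$. If $|E\setminus E'|\ge2\Delta(\operatorname{rk}E-\operatorname{rk}E')$ for every flat $E'$, then $\mathcal M$ has a base which is an independent set of $\mathcal C$.
\end{theorem}

This is \cite[Theorem 4.5]{AB} applied to the independence complex of $\mathcal C$. The only other input is the standard bound $\eta\ge|V|/(2\Delta)$ on the connectivity parameter of the independence complex of a graph on $V$ with maximum degree at most $\Delta$; see \cite{AB,meshulam}.

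We also need a form of the inequality of Coulhon and Saloff-Coste \cite{CSC}.

\begin{lemma}\label{lem:iso}
Let $V\le d^h$, and let $Y\subseteq V(Q)$ satisfy $V/2\le|Y|\le|V(Q)|/2$. Then $\Omega(V/N)$ alternets outside $Y$ have a neighbour in $Y$.
\end{lemma}

\begin{proof}
Let $R$ be the least radius for which balls in $Q$ have size $B\ge2|Y|$. Join each ordered pair at distance at most $R$ by a uniformly random geodesic. By transitivity, each alternet lies on at most $(R+1)B$ of these in expectation. At least $|Y|B/2$ of them lead from $Y$ to its complement. So $Y$ has at least $|Y|/(2R+2)$ outside neighbours.

A ball of radius $R-1$ contains $\lfloor R/(2h+1)\rfloor$ disjoint balls of radius $h$, centred along a geodesic, and each has size at least $V$. Hence $R+1=O(h|Y|/V)$, and the claim follows as $h\le N$.
\end{proof}

\begin{lemma}\label{lem:connect}
There is a cycle factor $F'$ in which every cycle contains a middle vertex, every hub has a half carrying its default matchings, and the underlying multigraph of the hub digraph has four edge-disjoint spanning trees.
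\end{lemma}

\begin{proof}
For a vertex $v$, let $\alpha(v)$ be the first hub of the strand containing the arc of $F$ that leaves $v$. Let $\beta(v)$ be the last hub of the strand containing the arc of $F$ that enters $v$. Form a multigraph $\mathcal G$ on the hubs, with an edge $\alpha(u)\beta(v)$ for every arc $uv$ of $D$.

We claim that every partition $\mathcal P$ of the hubs is crossed by at least $N^7L(|\mathcal P|-1)$ edges of $\mathcal G$. In each alternet, label the tails by $\alpha$ and the heads by $\beta$. Say that the alternet \emph{meets} a part $\Pi$ if one of its labels is in $\Pi$, and is \emph{pure} for $\Pi$ if all are. Alternets are connected. So one that meets $\Pi$ without being pure contains an arc whose edge in $\mathcal G$ leaves $\Pi$.

By (F2), at least $V=\lfloor p\ell/(2m)\rfloor\ge N^9L/5$ alternets meet $\Pi$, and $V$ is polynomial. Moreover, every neighbour in $Q$ of a pure alternet meets $\Pi$. Indeed, let $v$ be a head of a pure alternet. If $v$ is a middle vertex, then $\alpha(v)=\beta(v)$. Otherwise $\alpha(v)=\alpha(u)$, where $u$ precedes $v$ in $F$. In both cases $\out(v)$ meets $\Pi$, and tails are symmetric.

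For all parts but at most one, at most half of the alternets are pure. For such a part, $\Omega(V/N)$ alternets meet it without being pure. This is immediate if fewer than $V/2$ are pure, and follows from Lemma~\ref{lem:iso} otherwise. Each crossing edge is counted for at most two parts, so the claim follows. In particular, $\mathcal G$ is connected.

Say that two arcs of $D$ \emph{conflict} if their alternets are equal, are used by a common strand, or lie in a common body. An arc conflicts with at most $m^2(mL+\kappa)\le2N^3L$ arcs, including itself. Apply Theorem~\ref{thm:AB} to the direct sum of four copies of the graphic matroid of $\mathcal G$, joining two elements if their arcs conflict. We may take $\Delta=8N^3L$, and the claim verifies the hypothesis. We obtain pairwise non-conflicting arcs which form four edge-disjoint spanning trees of $\mathcal G$.

For each chosen arc, replace the matching of its alternet by a perfect matching containing that arc. This is possible because alternets are regular and bipartite. Call the result $F'$. By (F1) and the absence of conflicts, each strand of $F$ has at most one arc in the changed alternets. So $F'$ is obtained by cutting some strands once and joining initial pieces to final pieces. Thus every cycle of $F'$ contains a middle vertex. Each chosen arc $uv$ lies on its own strand of $F'$, which leads from $\alpha(u)$ to $\beta(v)$. Finally, at most one alternet was changed in each body.
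\end{proof}

\section{The parity obstruction}\label{s:parity}

Let $G$ be an Eulerian digraph, with loops and parallel arcs allowed. A \emph{transition system} gives, at each vertex, a bijection from the entering arcs to the leaving arcs. It partitions the arcs into circuits. A transposition at one vertex changes the number of circuits by one. Two systems are \emph{equivalent} if they differ by an even permutation at every vertex. The next lemma is in the spirit of Xuong's theorem on maximum genus \cite{xuong}. Its contraction step is modelled on arguments of Catlin \cite{catlin} and Fink \cite{fink}.

\begin{lemma}\label{lem:parity}
If the underlying multigraph of $G$ has four edge-disjoint spanning trees, then every transition system with an odd number of circuits is equivalent to one with a single circuit.
\end{lemma}

\begin{proof}
We use induction on the number $\nu$ of vertices. For $\nu=1$ any Euler tour works. For $\nu=2$ there are at least two arcs in each direction, so an Euler tour visits the vertices in a cyclic pattern $u,v,u,v$. Its parity is wrong at both vertices or at neither. Transposing these visits at both vertices gives another Euler tour. So let $\nu\ge3$.

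Suppose that a proper subset $X$ with $|X|\ge2$ induces four edge-disjoint spanning trees. Contract $X$, and choose transitions at the new vertex so that the number of circuits is odd. By induction we obtain a tour. Keep its transitions outside $X$, restore the original ones in $X$, and replace each excursion from $X$ by an arc. This gives an Eulerian digraph on $X$ with four edge-disjoint spanning trees and an odd number of circuits. A second application of induction finishes this case.

Write $e(X)$ for the number of arcs inside $X$ other than loops, and put $\df(X)=4(|X|-1)-e(X)$. Nash-Williams' theorem \cite{NW} says that a graph with $\df(V)=0$ and $\df(X)\ge0$ for all non-empty $X$ is a union of four spanning trees. So we may now assume that $\df(X)\ge1$ for every proper subset with $|X|\ge2$.

Choose a vertex $v$ incident with as few non-loop arcs as possible, say $2j$, and call these arcs \emph{spokes}. Put $V'=V(G)\setminus\{v\}$ and $e=e(V(G))$. We have $e\ge j\nu$, $e\ge4(\nu-1)$ and $e-2j<4(\nu-2)$. Hence $j=3$ and $\df(V')\in\{1,2\}$. For a non-empty $X\subsetneq V'$, the inequality $\df(X\cup\{v\})\ge1$ shows that
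\begin{equation}\label{eq:spokes}
\text{at most $\df(X)+3$ spokes meet $X$.}
\end{equation}

Traverse all loops at $v$ after one fixed entering spoke. Then three of the six pairings of entering with leaving spokes have the required parity, and together they use each of the nine possible pairs once. Each pairing replaces $v$ by three new arcs on $V'$. By induction, it suffices to find one after which there are four edge-disjoint spanning trees. If $\df(V')=1$, a single new arc that is not a loop suffices, and one exists by \eqref{eq:spokes}.

Let $\df(V')=2$, and call a subset of $V'$ \emph{tight} if its value of $\df$ is one. Two new non-loop arcs suffice unless they lie in a common tight set. A tight set meets at most four spokes. If two tight sets share at least two vertices, then their union is tight, by submodularity of $\df$. Hence a pairing that creates no loop succeeds, since otherwise a tight set would meet all six spokes.

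So suppose that each of the three pairings creates a loop. If a vertex met two entering spokes and one leaving spoke, then pairing that leaving spoke with the third entering spoke would create no loop. The reverse situation is excluded in the same way. So there are three vertices $w_1,w_2,w_3$, each meeting one entering and one leaving spoke, and each pairing creates exactly one loop. If all three fail, then each pair $w_i,w_j$ lies in a tight set $X_{ij}$. Two of these sets cannot share two vertices, as their union meets six spokes. Their union therefore has $\sum|X_{ij}|-3$ vertices and at least $\sum(4|X_{ij}|-5)$ non-loop arcs. Its value of $\df$ is negative, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $F'$ from Lemma~\ref{lem:connect}. It determines a transition system of its hub digraph, whose circuits correspond to the cycles of $F'$. In each hub, fix a half carrying its default matchings. By (H1), we can change the transitions by arbitrary admissible permutations, independently at the different hubs. Each resulting system is realised by a cycle factor of $D$ with one cycle for each circuit.

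If $k$ is even, then all permutations are admissible. So any Euler tour of the hub digraph gives a Hamilton cycle. If $k$ is odd, then all cycle factors of $D$ have the same sign, so their numbers of cycles have the same parity. If this parity is odd, Lemma~\ref{lem:parity} gives a Hamilton cycle. This proves (i).

If the parity is even, apply a transposition at one hub $H$ and then use Lemma~\ref{lem:parity}. We get a tour whose transitions can be realised at every hub other than $H$, and we realise them. The tour consists of $p$ disjoint excursions from the fixed half of $H$, so one of these has at most $n/p$ vertices. Transposing the two visits to $H$ at its ends closes it into a circuit, and makes the transitions at $H$ realisable. We obtain exactly two cycles, one of length at most $n/p+\kappa\le n/\log^{30}n$. This proves (ii). An arc between the two cycles gives a Hamilton path.
\end{proof}

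\begin{proof}[Proof of Corollary~\ref{cor:rankin}]
The alternets are cycles of length $2k$, whose sets of tails are the cosets $x\langle c\rangle$. A cycle of length $t$ in the alternet graph gives a relation with $t$ letters $a^{\pm1}$ which is non-trivial in $\mathbb Z_k*\mathbb Z$. So Theorem~\ref{thm:main} applies with $d=2$ and $m=k$. The two matchings of an alternet differ by a $k$-cycle. If $k$ is even, there are cycle factors of both parities. If $k$ is odd, all have the parity of the factor $x\mapsto xa$, whose number of cycles is the index of $\langle a\rangle$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:four}]
Contracting a perfect matching of an alternet gives a strongly connected $(d-1)$-regular digraph. Thomassen \cite{thomassen} proved that every strongly connected digraph with all in- and out-degrees at least three has a directed cycle of even length. Switching the matching along this cycle changes the parity of a cycle factor of $D$. So case (i) of Theorem~\ref{thm:main} applies.
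\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} decides Hamiltonicity only under its girth hypothesis. It does not improve the general lower bound of \cite{LM} on the circumference, and it does not settle the conjecture of Lov\'asz. Some hypothesis is needed: Milnor's examples have no Hamilton path, and the parity examples in \cite{LM} have a linear perimeter gap.

We expect that the dependence on $n$ can be removed. The main difficulty is that our hubs may have size polylogarithmic in $n$, while the local lemma needs short relations to be rarer than hubs.

\begin{conj}
For every $m$ there is a $g$ such that the following holds. A connected vertex transitive digraph whose alternets have $m$ tails, and whose alternet graph has girth at least $g$, is Hamiltonian if and only if some cycle factor has an odd number of cycles.
\end{conj}

Our hypothesis also forces the alternets to be small, namely $m\le d^{g/C}$. We use this to change the matching in one alternet at little cost elsewhere. Large alternets have many more perfect matchings, and Corollary~\ref{cor:four} suggests that a large degree alone might suffice.

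\begin{qn}
Is there a constant $d_0$ such that every connected vertex transitive digraph of out-degree at least $d_0$ is Hamiltonian?
\end{qn}

\end{document}
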